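\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
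\DeclareMathOperator{\Err}{Err}

\begin{document}

\title{Subconvexity for Asai $L$-functions of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a subconvex bound in the level aspect for the Asai $L$-function of a Hilbert or Bianchi newform whose level is a split prime. The proof combines amplification with a power saving equidistribution theorem for Hecke points moved by a M\"obius transformation with quadratic irrational coefficients.
\end{abstract}

\maketitle

\section{Introduction}
Consider a real or imaginary quadratic field $F$ with discriminant $D$ and ring of integers $\OO$, a split prime
\[
p\OO=\pp\pp',\qquad \pp\neq\pp',
\]
and a cuspidal automorphic representation $\pi$ of $\PGL_2(\A_F)$ of conductor $\pp$. In classical terms, $\pi$ is a Hilbert newform (holomorphic or not) or a Bianchi newform of level $\pp$ and trivial character. Let $\lambda(\fa)$ be its Hecke eigenvalues in the unitary normalization. In 1977 Asai \cite{Asai} introduced the $L$-function obtained by restricting these eigenvalues to rational integers. In our setting it is
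\begin{equation}\label{asai}
L(s,\As\pi)=(1-p^{-2s})\zeta(2s)\sum_{n\ge1}\frac{\lambda(n\OO)}{n^s}.
\end{equation}
It has degree four and conductor $|D|p^2$, so the convexity bound is
\[
L(1/2+it,\As\pi)\ll p^{1/2+\epsilon}.
\]

If $F$ is replaced by the split algebra $\Q\times\Q$, then \eqref{asai} becomes the Rankin--Selberg convolution of a form of level $p$ with a form of level one. In that case Kowalski--Michel--VanderKam \cite{KMV} saved a power of $p$; see also \cite{HM}, \cite{MV2}. When $F$ is a field, other aspects have been treated. Nelson's theorem \cite{Nel} gives subconvexity in the $t$-aspect, Luo \cite{Luo} and Li--Qi \cite{LQ} studied the second moment in the weight aspect, and Assing--Blomer \cite{AB} proved a subconvex bound for the convolution of a fixed Asai lift with a form of growing level over $\Q$. As far as we know, when the level of $\pi$ itself grows the best available estimate is the general one of Soundararajan--Thorner \cite{ST} (see also \cite{Sou}), namely
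\begin{equation}\label{weak}
L(1/2+it,\As\pi)\ll p^{1/2}(\log p)^{-c}
\end{equation}
for some $c>0$. We replace the logarithm in \eqref{weak} by a power of $p$.

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that
\[
L(1/2+it,\As\pi)\ll p^{1/2-\delta}.
\]
The implied constant depends only on $F$ and on an upper bound for $|t|$ and for the archimedean parameters of $\pi$.
\end{thm}

\begin{rem}
The theorem is unconditional and $F$ may have any class number. The value of $\delta$ given by the proof is effective but very small. We do not treat inert or composite levels, or non-trivial central characters.
\end{rem}

We deduce Theorem \ref{thm:main} from an equidistribution result in the space $X=\SL_2(\Z)\backslash\SL_2(\R)$ of unimodular lattices of row vectors. A line $x\in\PP(\Fp)$ defines the Hecke point
\[
\Lambda_x=p^{-1/2}\{v\in\Z^2:\ v\bmod p\in x\}\in X.
\]
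We write $[v]$ for the line spanned by $v\bmod p$. Matrices over $\OO$ that are invertible modulo $\pp$ act on the right on $\PP(\OO/\pp)=\PP(\Fp)$. The \emph{height} of $\alpha\in F$ is the least $H$ such that $\alpha=(a+b\sqrt D)/c$ with rational integers $|a|,|b|,|c|\le H$. For a function on $X$ or on $\R^2$, let $\|\cdot\|$ be the sum of its supremum norm and its Lipschitz constant.

\begin{thm}\label{thm:mixing}
There is an absolute constant $\eta>0$ such that the following holds when $p$ is large in terms of $F$. Let $\gamma\in\GL_2(F)$ have entries in $\OO$ of height at most $p^{\eta}$, and suppose that $\gamma$ is not a scalar multiple of a rational matrix. Then for every bounded Lipschitz function $\phi$ on $X$ and every Lipschitz function $W$ on $\R^2$ supported in the disc of radius $p^{\eta}$ about the origin,
\begin{equation}\label{mixing}
\sum_{0\neq v\in\Z^2}W\Bigl(\frac{v}{\sqrt p}\Bigr)\phi(\Lambda_{[v]\gamma})
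=p\int_{\R^2}W\int_X\phi+O_F\bigl(p^{1-\eta}\|W\|\|\phi\|\bigr).
\end{equation}
\end{thm}

Theorem \ref{thm:mixing} says that $\Lambda_x$ and $\Lambda_{x\gamma}$ are independent, provided that the first point is tested against an incomplete Eisenstein series. Problems of this type go back to the mixing conjecture of Michel--Venkatesh \cite{MV1}. They were studied in \cite{Kha}, \cite{BBK}, \cite{Kim} for CM points and in \cite{BM} for Hecke points and diagonal $\gamma$. For general shifts, those results are qualitative or save a power of a logarithm, while amplification requires a power of $p$.

In the split case, the method of \cite{KMV} reduces the amplified second moment to shifted convolution sums for the fixed form of level one. Over a field there is no such fixed form. We write the coefficient sum of \eqref{asai} as a period over the modular curve, in the spirit of \cite{Ven}, and amplify $\pi$ as in \cite{DFI}, \cite{IS}. As in the work of Fouvry--Kowalski--Michel \cite{FKM}, the off-diagonal terms are correlations of a function on $\PP(\Fp)$ with its M\"obius transforms. These are the sums \eqref{mixing}. Their variables have length $p^{1/2}$, which is just too short for completion.

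The main new point is that the irrationality of $\gamma$ provides many multiplicative structures on $\Z^2$. Write $v\gamma=(w_1,w_2)$. For all but two integers $j$, the map $v\mapsto w_1+jw_2$ embeds $\Z^2$ in $\OO$. If $w_1+jw_2=\kappa\nu$, then after a rational change of coordinate the point $[v]\gamma$ takes the form
\begin{equation}\label{affineintro}
\alpha_j\frac{\kappa'}{\kappa}\cdot\frac{\nu'}{\nu}+\beta_j,
\end{equation}
where the prime denotes conjugation. For a single $j$, extracting a small factor $\kappa$ is the device of Daboussi--K\'atai \cite{Kat} and Bourgain--Sarnak--Ziegler \cite{BSZ}. It saves at most a logarithm, because $w_1+jw_2$ may be prime. By using polynomially many $j$ we reach all $v$ outside a set of relative size $p^{-c}$. It then remains to show that the affine maps \eqref{affineintro} with different $\kappa$ give independent points of $X$. We prove this by high moments and by Ratner's shearing argument \cite{Rat}.

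Section \ref{sec:notation} fixes the notation and records the standard facts that we use. In Section \ref{sec:explicit} we derive the period formula for the coefficient sum. The independence of affine images of a discrete horocycle is established in Section \ref{sec:horocycle}. Sections \ref{sec:mixing} and \ref{sec:main} contain the proofs of Theorems \ref{thm:mixing} and \ref{thm:main}, respectively.

\section{Notation and preliminary results}\label{sec:notation}
Throughout, $p$ is sufficiently large, and $\epsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $F$, on $\epsilon$ and on fixed integer parameters. In statements involving $\pi$ they may also depend on the upper bound in Theorem \ref{thm:main}. The average over $y\in\Fp$ is denoted by $\E_y$, and the \emph{density} of a subset of $\Fp$ is its cardinality divided by $p$. We fix a norm $|\cdot|$ on $F_\infty=F\otimes\R$.

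Let $G=\SL_2(\R)$, let $|g|$ be the Euclidean norm of a matrix, and put
\[
n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad
\bar n(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
We equip $X$ with the invariant probability measure and with the distance induced by a left-invariant Riemannian metric on $G$. Right translation by $g$ expands distances by a factor $O(|g|^2)$. For $z\in X$, let $\hgt(z)$ be the maximum of $1$ and the reciprocal of the length of a shortest non-zero vector of $z$. Then $z=\Z^2g$ for some $g$ with $|g|\ll\hgt(z)$.

Let $T_m\phi(z)$ be the mean value of $\phi(m^{-1/2}z_1)$ over the sublattices $z_1\subset z$ of index $m$. There are absolute constants $0<\vartheta\le1/2$ and $A\ge1$ such that
\begin{gather}
\int_X\phi_1(z)\phi_2(zn(u))\,dz-\int_X\phi_1\int_X\phi_2\ll(1+|u|)^{-\vartheta}\|\phi_1\|\|\phi_2\|,\label{decay}\\
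T_m\phi(z)-\int_X\phi\ll m^{-\vartheta}\hgt(z)^A\|\phi\|.\label{hecke}
\end{gather}
These are the polynomial mixing of the horocycle flow \cite{Rat2} and the equidistribution of Hecke points \cite{COU}. The form \eqref{hecke} follows from the $L^2$-bound for $T_m$ by smoothing $\phi$ and applying Sobolev's inequality on a ball of radius $\asymp\hgt(z)^{-2}$.

We have $\Lambda_{x\sigma}=\Lambda_x\sigma$ for $\sigma\in\SL_2(\Z)$. For $y\in\Fp$ let
\begin{equation}\label{zdef}
z(y)=\Lambda_{[1:y]}=\Z^2n(y/p)a(1/p),\qquad\text{so that}\qquad z(y+1)=z(y)n(1).
\end{equation}
Field operations increase heights at most polynomially. A non-zero element of $F$ of height at most $p^{1/3}$ is a unit at $\pp$, and we use the same symbol for its image in $\Fp$.

\begin{lem}\label{lem:height}
If $\alpha\in F\setminus\Q$ has height $H\le p^{1/3}$, then $\hgt(z(\alpha))\ll H$.
\end{lem}
\begin{proof}
Write $\alpha=(a+b\sqrt D)/c$ with $b\ne0$. If $(q,d)\in\Z^2$ is non-zero and $d\equiv q\alpha$, then $cd-qa-qb\sqrt D$ is a non-zero element of $\pp$. Its norm is at least $p$ in absolute value, so $H|(q,d)|\gg\sqrt p$.
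\end{proof}

The next lemma is the high moment argument of Burgess \cite{Bur}. We use it as a finite form of the disjointness of independent processes from processes of zero entropy \cite{Fur}.

\begin{lem}\label{lem:moment}
Fix $k\ge1$. Let $\Psi_t:\Fp\to[-2,2]$ be functions indexed by a finite set $I$. Suppose that
\[
\E_y\Psi_{t_1}(y)\cdots\Psi_{t_{2k}}(y)\ll|I|^{-k}
\]
whenever some index occurs exactly once among $t_1,\dots,t_{2k}$. Then for any finite set $\mathcal C\subset[-1,1]^I$ the inequality
\[
\max_{c\in\mathcal C}\Bigl|\sum_{t\in I}c_t\Psi_t(y)\Bigr|\le|I|^{3/4}
\]
holds outside a set of density $O(|\mathcal C||I|^{-k/2})$.
\end{lem}
\begin{proof}
There are $O(|I|^k)$ tuples in which no index occurs exactly once. Hence for each $c$ the $2k$-th moment of the sum is $O(|I|^k)$. Apply Markov's inequality and sum over $c$.
\end{proof}

On any real Lie group there are real, compactly supported $C^1$ functions $\chi_1,\chi_2$ and left-invariant differential operators $\mathcal D_1,\mathcal D_2$ such that
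\begin{equation}\label{parametrix}
f(g)=\sum_{i=1}^2\int\chi_i(g_1)(\mathcal D_if)(gg_1)\,dg_1
\end{equation}
for all smooth $f$. To see this, truncate a local fundamental solution of a high power of a Laplacian; compare \cite[\S4]{Art}.

We turn to $\pi$. In $\PGL_2$ we write $a(t)=\operatorname{diag}(t,1)$, which agrees with the notation above, and we map $G$ diagonally to $\PGL_2(F_\infty)$. Let $\dd=\sqrt D\,\OO$ be the different. Let $\psi$ be the character of $F\backslash\A_F$ with $\psi_\infty(x)=\exp(2\pi i\Tr x)$. Let $\Wh_{\rm fin}$ be the new Whittaker vector of the finite part of $\pi$, normalized by
\[
\Wh_{\rm fin}(a(t))=\lambda(t\dd)\Nm(t\dd)^{-1/2},
\]
where $\lambda$ vanishes on non-integral ideals. We call $f\in\pi$ \emph{admissible} if
\begin{equation}\label{whittaker}
f(g)=\sum_{\alpha\in F^\times}\Wh_\infty(a(\alpha)g_\infty)\Wh_{\rm fin}(a(\alpha)g_{\rm fin})
\end{equation}
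and every fixed Sobolev norm of $\Wh_\infty$ is $O(1)$. The underlying Hilbert norm is that of the Kirillov model $L^2(F_\infty^\times)$. Admissibility is preserved by any fixed left-invariant differential operator.

In the Kirillov model the Lie algebra acts by differential operators that depend polynomially on the Casimir eigenvalues. Therefore, prescribing $t\mapsto\Wh_\infty(a(t))$ in a bounded subset of $C_c^\infty(F_\infty^\times)$ gives an admissible $f$. The upper triangular subalgebra acts by invariant derivatives and by multiplication by the coordinates of $t$. So Sobolev's inequality on $F_\infty^\times$ gives, for admissible $f$,
\begin{equation}\label{whitdecay}
\Wh_\infty(a(t)k)\ll(1+|t|)^{-10},\qquad k\in\operatorname{SO}(2).
\end{equation}
The known upper bounds at the edge of the critical strip \cite{Mol}, \cite{Bru} and the Rankin--Selberg formula \cite[\S2.2]{MV2} give
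\begin{equation}\label{rankin}
\sum_{\fa}\frac{|\lambda(\fa)|^2}{\Nm(\fa)^{1+\epsilon}}\ll p^\epsilon,\qquad
\int_{\PGL_2(F)\backslash\PGL_2(\A_F)}|f|^2\ll L(1,\operatorname{Ad}\pi)\ll p^\epsilon.
\end{equation}
Here the Haar measure is independent of $p$ and gives mass one to the standard maximal compact subgroup at each finite place.

By \cite{Ram}, \cite{Kri}, the function \eqref{asai} is the standard $L$-function of a self-dual automorphic representation of $\GL_4(\A_\Q)$. The component $\pi_\pp$ is an unramified twist of the Steinberg representation, while $\pi_{\pp'}$ is unramified. Thus $\pi$ is neither dihedral nor a twist of its Galois conjugate, and $\As\pi$ is cuspidal by \cite{PR}. By \cite{BB} it satisfies the bound $7/32$ towards the Ramanujan conjecture. Applying \cite{Mol} to $\As\pi$, we have
\begin{equation}\label{trivial}
\sum_{n\le N}|\lambda(n\OO)|\ll N(pN)^\epsilon.
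\end{equation}
The approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK} and a dyadic partition of unity give
\begin{equation}\label{afe}
L(1/2+it,\As\pi)\ll 1+p^\epsilon\sup_{N,V}\frac{|\Sigma(N)|}{\sqrt N},\qquad
\Sigma(N)=\sum_{n\ge1}\lambda(n\OO)V\Bigl(\frac nN\Bigr).
\end{equation}
Here $1/2\le N\le p^{1+\epsilon}$, and $V$ runs over smooth functions supported in $[1/2,2]$ with $V^{(j)}\ll_j1$.

\section{Explicit formula for the coefficient sum}\label{sec:explicit}
In this section we express $\Sigma(N)$ as an integral over a fundamental domain $\mathcal F$ for $\SL_2(\Z)\backslash G$. We take $\mathcal F$ to consist of matrices
\[
h=n(u)a(y(h))k,\qquad |u|\le1/2,\quad y(h)\ge\sqrt3/2,\quad k\in\operatorname{SO}(2).
\]
Let $K_\pp=\PGL_2(\OO_\pp)$ and let $K_0\subset K_\pp$ be the stabilizer of $[0:1]\in\PP(\Fp)$. Admissible vectors are $K_0$-invariant. For each $x\in\PP(\Fp)$ choose $k_x\in K_\pp$ with $xk_x=[0:1]$. These elements represent $K_\pp/K_0$. Since $\pi_\pp$ has no $K_\pp$-invariant vector, an admissible $f$ satisfies
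\begin{equation}\label{new}
\sum_{x\in\PP(\Fp)}f(gk_x)=0.
\end{equation}

\begin{lem}\label{lem:period}
The sum $\Sigma(N)$ is a sum of two expressions of the form
\begin{equation}\label{period}
\int_{\mathcal F}\sum_{x\in\PP(\Fp)}f(hk_x)P_x(h)\,dh,\qquad
P_x(h)=\sum_{\substack{v\in\Z^2\ \mathrm{primitive}\\ [v]=x}}W\Bigl(\frac{vh}{\sqrt N}\Bigr),
\end{equation}
where $f$ is admissible and $W\in C_c^1(\R^2\setminus\{0\})$ is a fixed real function.
\end{lem}
\begin{proof}
Choose an admissible $f_0$ such that $\Wh_\infty(a(t/\sqrt D))=tV(t)$ for $t\in\R^\times\subset F_\infty^\times$. The elements of $\dd^{-1}$ of trace zero are $n/\sqrt D$ with $n\in\Z$. Hence \eqref{whittaker} gives
\[
\Sigma(N)=N\int_0^1f_0(n(u)a(1/N))\,du.
\]
Apply \eqref{parametrix} on $G$. We obtain two terms, each with an admissible $f$ and a fixed $\chi\in C_c^1(G)$, of the form
\[
N\int_Gf(g)\int_0^1\chi(a(N)n(-u)g)\,du\,dg
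=\int_{n(\Z)\backslash G}f(g)\int_\R\chi(n(u)a(N)g)\,du\,dg.
\]
Define $W((0,1)g)=\int_\R\chi(n(u)g)\,du$. The inner integral on the right is then $W((0,1)g/\sqrt N)$. Write $g=\sigma h$ with $h\in\mathcal F$ and $\sigma\in n(\Z)\backslash\SL_2(\Z)$. The vector $v=(0,1)\sigma$ runs over all primitive vectors. By automorphy, $f(\sigma h)=f(h\sigma_{\rm fin}^{-1})=f(hk_{[v]})$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:cusp}
For $N\le p^{1+\epsilon}$ and $Y\ge1$, the region $y(h)>Y$ contributes $O(p^{1+\epsilon}/Y)$ to \eqref{period}.
\end{lem}
\begin{proof}
A unimodular lattice has $O(1+r^2)$ primitive vectors of length at most $r$. Indeed, unless they are all collinear, angularly consecutive ones span disjoint triangles of area at least $1/2$. Applying this to $\Lambda_xh$, we get $P_x(h)\ll1+N/p\ll p^\epsilon$. The region has measure $O(1/Y)$, so it suffices to prove that
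\begin{equation}\label{fourierbound}
\sum_x|f(hk_x)|^2\ll p^{1+\epsilon}\qquad(h\in\mathcal F).
\end{equation}

The term $x=[0:1]$ is $O(1)$ by \eqref{whittaker} and \eqref{whitdecay}. For $x=[1:b]$ we may take
\[
k_x=n(-b)\begin{pmatrix}0&1\\1&0\end{pmatrix}=n(-b)a(p)\begin{pmatrix}0&1\\p&0\end{pmatrix}\in\PGL_2(F_\pp).
\]
The last matrix is the Atkin--Lehner element, which acts on the new vector by a sign. Therefore
\[
f(hk_x)=\pm\sum_{0\ne\alpha\in(\pp\dd)^{-1}}\frac{\lambda(\alpha\pp\dd)}{\Nm(\alpha\pp\dd)^{1/2}}\Wh_\infty(a(\alpha)h)\psi_\pp(-\alpha b).
\]
We use orthogonality in $b$ and then Cauchy's inequality in each class of $\alpha$ modulo $\dd^{-1}$. The sum of $(1+|\alpha|)^{-3}$ over such a class is $O(1)$. By \eqref{whitdecay},
\[
\sum_{b\in\Fp}|f(hk_{[1:b]})|^2\ll p\sum_{\alpha}\frac{|\lambda(\alpha\pp\dd)|^2}{\Nm(\alpha\pp\dd)}(1+|\alpha|)^{-17}
\ll p\log p\sum_\fa\frac{|\lambda(\fa)|^2}{\Nm\fa}\Bigl(1+\frac{\Nm\fa}{p}\Bigr)^{-1},
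\]
where the logarithm accounts for the units of $\OO$. Now \eqref{fourierbound} follows from \eqref{rankin}.
\end{proof}

\section{Correlations along discrete horocycles}\label{sec:horocycle}
In view of \eqref{affineintro}, we need the joint distribution of several points $z(\alpha y+\beta)$ as $y$ runs over $\Fp$. We start with the translates $z(y+\beta)$. For continuous horocycles their independence was proved by Marklof--Str\"ombergsson \cite{MS}. Far more general theorems with polynomial rates are due to Lindenstrauss--Mohammadi--Wang \cite{LMW} for two factors and are sketched in \cite{LMY} for any number of factors. We give a direct proof of the case that we need, based on the shearing of nearby orbits \cite{Rat} and on \eqref{hecke}.

For $g\in G$ and $\rho>0$ define the tube
\[
\TT(g,\rho)=\{\Z^2g\,\bar n(\xi)a(e^\sigma)n(b):\ |\xi|,|\sigma|\le\rho,\ |b|\le1\}\subset X.
\]

\begin{lem}\label{lem:tubes}
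Let $\beta\in\Fp$ satisfy $\hgt(z(\beta))\le p^{1/8}$. Let $B$ exceed a large absolute constant, let $|g_1|,|g_2|\le B$, and let $0<\rho_1,\rho_2\le B^{-5}$. Then the set of $y$ such that
\[
z(y)\in\TT(g_1,\rho_1),\qquad z(y+\beta)\in\TT(g_2,\rho_2)
\]
has density $O\bigl(B^{18}(\rho_1^2\rho_2\log p+\rho_1^{-1}p^{-\vartheta/(5A)})\bigr)$.
\end{lem}
\begin{proof}
We may assume that $B\le p^{1/4}$, since otherwise the bound is trivial. One of the rows of $\pm g_2$ has first entry in $[1/(2B),B]$. Hence for each $y$ under consideration, $z(y+\beta)$ contains a vector $p^{-1/2}(c,d)$ with $d\ll B\sqrt p$ and with $c$ in a fixed interval
\[
I\subset[\sqrt p/(4B),\,2B\sqrt p]
\]
of length $O(B\rho_2\sqrt p)$. Represent $y$ and $\beta$ by integers and write $d=c(y+\beta)-bp$. By \eqref{zdef},
\[
z(y)=z_{b,c}\,n(d/c),\qquad z_{b,c}=\Z^2n(b/c-\beta/p)a(1/p),\qquad d/c\ll B^2.
\]
The pair $(c,\,b\bmod c)$ determines $y\in\Fp$ up to $O(B^2)$ possibilities.

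The point $z_{b,c}$ lies in the set $\TT^*$ of all $zn(u)$ with $z\in\TT(g_1,\rho_1)$ and $u\ll B^2$. This set is within distance $O(B^4\rho_1)$ of a curve of length $O(B^2)$, so it is covered by $O(B^2/\rho_1)$ balls of radius $O(B^4\rho_1)$. The function $\phi=\max(0,1-\dist(\cdot,\TT^*)/\rho_1)$ therefore satisfies $\int\phi\ll B^{14}\rho_1^2$ and $\|\phi\|\ll1/\rho_1$. The number of our $y$ is
\begin{equation}\label{tubecount}
\ll B^2\sum_{c\in I}\sum_{b\bmod c}\phi(z_{b,c}).
\end{equation}
For fixed $c$, the lattices $\sqrt c\,z_{b,c}$ are distinct sublattices of index $c$ in
\[
z_c=\Z^2n(-c\beta/p)a(c/p),
\]
and there are $O(c\log p)$ sublattices of this index in total. Put $Y=p^{\vartheta/(4A)}\le p^{1/8}$. If $\hgt(z_c)\le Y$, then \eqref{hecke} gives
\[
\sum_{b\bmod c}\phi(z_{b,c})\ll B\sqrt p\,(\log p)\bigl(B^{14}\rho_1^2+B\rho_1^{-1}p^{-\vartheta/4}\bigr).
\]
There are $O(B\rho_2\sqrt p+1)$ values of $c$, so these terms make an acceptable contribution to \eqref{tubecount}.

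Suppose that $\hgt(z_c)>Y$. Then some non-zero vector
\[
\bigl(q\sqrt{c/p},\ (m-qc\beta/p)\sqrt{p/c}\bigr),\qquad q,m\in\Z,
\]
has length less than $1/Y$. Here $q\ne0$ because $c<p$. It follows that $p^{-1/2}(qc,\,qc\beta-mp)$ is a vector of $z(\beta)$ of length at most $r=(2B)^{1/2}p^{1/4}/Y$. Since $r\ge\hgt(z(\beta))$, there are $O(r^2)$ such vectors. By the divisor bound, each comes from $O(p^\epsilon)$ values of $c$. Estimated trivially, these $c$ contribute $O(B^4p^{1+\epsilon}Y^{-2})$ to \eqref{tubecount}, which is also acceptable.
\end{proof}

\begin{lem}\label{lem:drift}
Let $R$ be large and $U\ge R^7$. Suppose that
\[
z=\Z^2g\,\bar n(\xi)a(e^\sigma)n(b),\qquad z^*=\Z^2g\,\bar n(\xi^*)a(e^{\sigma^*})n(b^*),
\]
where $|\sigma|,|b|,|b^*|\le1$, $\sigma^*-\sigma\ll U^{-1}$ and $\xi^*-\xi\ll U^{-2}$. Put
\begin{equation}\label{wdef}
w(u)=(\sigma^*-\sigma)u-e^\sigma(\xi^*-\xi)u^2.
\end{equation}
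Then for $0\le u\le R^2U$ we have
\[
\dist\bigl(z^*n(u),\,zn(u+w(u))\bigr)\ll R^6/U+|b|+|b^*|.
\]
\end{lem}
\begin{proof}
Let $\sigma_0=\sigma^*-\sigma$, $\xi_0=e^\sigma(\xi^*-\xi)$, $u_1=e^{\sigma_0}(u+b^*)$ and $d=1+\xi_0u_1$. Multiplying matrices, we find that
\[
z^*n(u)=zn(-b)\bar n(\xi_0)n(u_1)a(e^{\sigma_0})
=z\,n\Bigl(\frac{u_1}{d}-b\Bigr)\begin{pmatrix}1/d&0\\ \xi_0&d\end{pmatrix}a(e^{\sigma_0}).
\]
The last two matrices are within $O(R^2/U)$ of the identity. Moreover,
\[
u_1/d=u_1-\xi_0u_1^2+O(R^6/U)=u+w(u)+O(R^6/U+|b^*|).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:parallel}
For each $M\ge1$ there is $\delta_M>0$ with the following property. If $\beta_1,\dots,\beta_M\in\Fp$ satisfy $\hgt(z(\beta_m-\beta_l))\le p^{1/8}$ for all $m\neq l$, then
\[
\E_y\prod_{m=1}^M\phi_m(z(y+\beta_m))=\prod_{m=1}^M\int_X\phi_m+O\Bigl(p^{-\delta_M}\prod_{m=1}^M\|\phi_m\|\Bigr).
\]
\end{thm}
\begin{proof}
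The case $M=1$ follows from \eqref{hecke} with $m=p$ and $z=\Z^2$. Let $M\ge2$ and assume the result for fewer factors. We may then suppose that all $\phi_m$ are real, with mean zero and $\|\phi_m\|\le1$. Write
\[
z_m(y)=z(y+\beta_m),\quad \Psi(y)=\prod_{m=2}^M\phi_m(z_m(y)),\quad \Phi(y)=\phi_1(z_1(y))\Psi(y).
\]
Let $C=\lceil(12M+22)/\vartheta\rceil$ and $J=2C(14M+20)$. Let $\eta_1>0$ be sufficiently small in terms of $M$, and set
\[
R=\lfloor p^{\eta_1}\rfloor,\quad Q=R^C,\quad U_j=Q^2R^j,\quad \rho=U_{J+2}^{-3},\quad \Delta=R^{-\vartheta/8}.
\]
We shall prove that $|\E_y\Phi(y)|<2\Delta$. If not, then after changing the sign of $\phi_1$ we may assume that $\E_y\Phi(y)\ge2\Delta$.

\emph{Step 1: correlation at all scales.} Let $\GG_0$ be the set of $y$ such that
\begin{equation}\label{allscales}
\frac1U\sum_{0\le u<U}\Phi(y+u)\ge\Delta\quad\text{for all integers }U\ge1.
\end{equation}
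By the maximal ergodic theorem for $y\mapsto y+1$, the sum of $\Delta-\Phi$ over the complement of $\GG_0$ is non-negative. Since $\Phi\le1$, the density of $\GG_0$ is at least $\Delta$.

\emph{Step 2: generic points.} For $w=(w_2,\dots,w_M)\in\R^{M-1}$ put
\[
\phi_{m,w}(z)=\phi_m(z)\phi_m(zn(w_m)),\qquad
\Theta_w(y)=\prod_{m=2}^M\phi_{m,w}(z_m(y)),
\]
and let $r(w)=\prod_{m\ge2}\int_X\phi_{m,w}$. By \eqref{decay},
\begin{equation}\label{rw}
r(w)\ll(1+|w|)^{-\vartheta}.
\end{equation}
For $|w|\le R^5$ we have $\|\phi_{m,w}\|\ll R^{10}$. The induction hypothesis, \eqref{zdef} and \eqref{decay} show that for integers $|u|\le Q$
\[
\E_y\Theta_w(y)=r(w)+O(Q^{-1}),\quad
\E_y\Theta_w(y)\Theta_w(y+u)=r(w)^2+O\Bigl(\frac{R^{20}}{(1+|u|)^{\vartheta}}\Bigr).
\]
Here we used that $(R^{10}Q^2)^Mp^{-\delta_{M-1}}\le Q^{-1}$ for small $\eta_1$. Define
\[
\Err(y)=\sup_{|w|\le R^5}\Bigl|\frac1Q\sum_{0\le u<Q}\Theta_w(y+u)-r(w)\Bigr|.
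\]
For fixed $w$ the expression under the supremum has mean square $O(R^{20}Q^{-\vartheta})$. As a function of $w$ it has Lipschitz constant $O(1)$. Using a net of mesh $1/R$, we get
\[
\E_y\Err(y)\ll R^{-1}+R^{6M+10}Q^{-\vartheta/2}\ll R^{-1}.
\]
Consequently, outside a set of density $O(R^{-1/2})$,
\begin{equation}\label{generic}
\frac1{U_j}\sum_{0\le u<U_j}\Err(y+u)\le R^{-1/2}\qquad(0\le j\le J+2).
\end{equation}
A non-zero integer vector of length less than $\sqrt p$ belongs to $\sqrt p\,z(y)$ for at most one $y$. Hence for every $H\ge1$
\begin{equation}\label{cuspdensity}
\text{the set }\{y:\hgt(z(y))>H\}\text{ has density }O(H^{-2}).
\end{equation}
So the set $\GG_1$ of those $y\in\GG_0$ which satisfy \eqref{generic} and $\hgt(z_m(y))\le R$ for all $m$ has density at least $\Delta/2$.

\emph{Step 3: localization.} The set of $g\in G$ with $|g|\ll R$ is covered by $O(R^2Q^{12})$ left translates of
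\[
\{\bar n(\xi)a(e^\sigma)n(b):\ |\xi|,|\sigma|,|b|\le Q^{-4}/2\}.
\]
By the pigeonhole principle there are matrices $g_m$ with $|g_m|\ll R$ and a set $\GG\subset\GG_1$ of density at least $Q^{-14M}\rho^2$ with two properties. First, for $y\in\GG$ and all $m$,
\[
z_m(y)=\Z^2g_m\,\bar n(\xi_m(y))a(e^{\sigma_m(y)})n(b_m(y)),
\]
where the three coordinates are at most $Q^{-4}/2$ in absolute value. Second, the points $(\xi_1(y),\sigma_1(y))$ lie in one square of side $\rho$. By Lemma \ref{lem:drift} with $U=U_J$, the second property implies
\begin{equation}\label{firstsame}
\phi_1(z_1(y^*+u))=\phi_1(z_1(y+u))+O(Q^{-1})\qquad(y,y^*\in\GG,\ 0\le u\le U_{J+2}).
\end{equation}
Define a pseudometric on $\GG$ by
\[
\tau(y,y^*)=\max_{2\le m\le M}\max\bigl(|\sigma_m(y)-\sigma_m(y^*)|,\ |\xi_m(y)-\xi_m(y^*)|^{1/2}\bigr).
\]
The diameter of $\GG$ is at most $1/U_0$.

\emph{Step 4: shearing.} Let $0\le j<J$ and $U=U_{j+2}$. We claim that if $y,y^*\in\GG$ and
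\begin{equation}\label{separated}
1/U_{j+1}<\tau(y,y^*)\le2/U_j,
\end{equation}
then
\begin{equation}\label{orthogonal}
\frac1U\sum_{0\le u<U}\Psi(y+u)\Psi(y^*+u)\ll R^{-\vartheta/2}.
\end{equation}
Apply Lemma \ref{lem:drift}, with $U_j$ in place of $U$, to $z_m(y)$ and $z_m(y^*)$ for each $m\ge2$. Let $w(u)\in\R^{M-1}$ be the vector formed by the polynomials \eqref{wdef}. Then
\[
\Psi(y+u)\Psi(y^*+u)=\Theta_{w(u)}(y+u)+O(Q^{-1}).
\]
For $0\le u\le U$ and $0\le s<Q$ we have $w(u)\ll R^4$ and $w(u+s)-w(u)\ll R^2/Q$. Replace $u$ by $u+s$ and average over $s$, at the cost of an error $O(Q/U)$. By \eqref{generic}, the left-hand side of \eqref{orthogonal} equals
\[
\frac1U\sum_{0\le u<U}r(w(u))+O(R^{-1/2}).
\]
By the lower bound in \eqref{separated}, for some $m$ the polynomial $t\mapsto w_m(Ut)$ has a coefficient of size $\gg R$. Its degree is at most two. So $|w_m(Ut)|\ge R^{1/2}$ on $[0,1]$ outside at most two intervals of total length $O(R^{-1/4})$. Now \eqref{orthogonal} follows from \eqref{rw}.

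\emph{Step 5: conclusion.} Suppose that $y_1,\dots,y_K\in\GG$ satisfy \eqref{separated} pairwise. By \eqref{allscales} and \eqref{firstsame},
\[
\frac1U\sum_{0\le u<U}\phi_1(z_1(y_1+u))\cdot\frac1K\sum_{i=1}^K\Psi(y_i+u)\ge\frac\Delta2.
\]
Cauchy's inequality and \eqref{orthogonal} give $\Delta^2/4\le K^{-1}+O(R^{-\vartheta/2})$, and hence $K\le R^{1/2}$. Taking a maximal separated subset, we see that every closed ball of radius $1/U_j$ in $\GG$ is covered by at most $R^{1/2}$ closed balls of radius $1/U_{j+1}$. After $J$ steps we find a ball of radius $1/U_J$ whose density in $\Fp$ is at least $Q^{-14M}\rho^2R^{-J/2}$.

Let $y_0$ be its centre and put $g_m^*=g_m\bar n(\xi_m(y_0))a(e^{\sigma_m(y_0)})$. Every $y$ in the ball satisfies
\[
z_1(y)\in\TT(g_1^*,2\rho),\qquad z_2(y)\in\TT(g_2^*,2/U_J).
\]
Lemma \ref{lem:tubes} with $B=Q$ and $\beta=\beta_2-\beta_1$ gives
\[
Q^{-14M}\rho^2R^{-J/2}\ll Q^{18}\bigl(\rho^2R^{-J}\log p+\rho^{-1}p^{-\vartheta/(5A)}\bigr).
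\]
For small $\eta_1$ the first term on the right dominates, so $R^{J/2}\ll Q^{14M+18}\log p$. This contradicts $R^{J/2}=Q^{14M+20}$.
\end{proof}

We now allow different slopes.

\begin{thm}\label{thm:affine}
For all $r,M\ge1$ there is $\eta(r,M)>0$, independent of $F$, with the following property. Let $\alpha_i\in F^\times$ and $\beta_{im}\in F$, for $1\le i\le r$ and $1\le m\le M$, have height at most $p^{\eta(r,M)}$. Suppose that
\[
\alpha_i/\alpha_j\notin\Q\quad(i\ne j),\qquad \beta_{im}-\beta_{il}\notin\Q\quad(m\ne l).
\]
Then
\[
\E_y\prod_{i,m}\phi_{im}(z(\alpha_iy+\beta_{im}))=\prod_{i,m}\int_X\phi_{im}+O\Bigl(p^{-\eta(r,M)}\prod_{i,m}\|\phi_{im}\|\Bigr).
\]
\end{thm}
\begin{proof}
After a change of variable we may assume that $\alpha_1=1$; the heights are then $p^{O(\eta(r,M))}$. The case $r=1$ follows from Lemma \ref{lem:height} and Theorem \ref{thm:parallel}. Let $r\ge2$, and assume the result for $r-1$ and all $M$. We may suppose that the $\phi_{im}$ are real and $\|\phi_{im}\|\le1$. Let $\Phi(y)$ be the product of the factors with $i=1$, and let $\Psi(y)$ be the product of the others. Put $\mu=\prod_{i\ge2}\prod_m\int\phi_{im}$. By the case $r=1$, it suffices to bound $\E_y\Phi(y)(\Psi(y)-\mu)$. Set
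\[
k=22M+2,\qquad \eta_0=\min_{1\le l\le2k}\eta(r-1,lM),\qquad H=p^{\eta_0/(2k)}.
\]

For $i\ge2$ the number $\alpha_i$ is irrational. So for any $m,l$ there is at most one integer $d$ with $\alpha_id+\beta_{im}-\beta_{il}\in\Q$, and $d=0$ occurs only when $m=l$. Avoiding these $O(1)$ differences greedily, we find a set $I$ of $\gg H$ integers in $[1,H]$ such that for each $i\ge2$ the numbers
\[
\alpha_it+\beta_{im}\qquad(t\in I,\ 1\le m\le M)
\]
are distinct modulo $\Q$. Their heights are at most $p^{\eta_0}$ if $\eta(r,M)$ is small enough.

Apply the induction hypothesis to powers of the $\phi_{im}$. It shows that the mixed moments of order at most $2k$ of the functions $\Psi(y+t)$, $t\in I$, agree up to $O(p^{-\eta_0})$ with those of independent random variables of mean $\mu$. Thus the functions $\Psi_t(y)=\Psi(y+t)-\mu$ satisfy the hypothesis of Lemma \ref{lem:moment}.

By \eqref{cuspdensity}, outside a set of density $O(H^{-2})$ all the points $z(y+\beta_{1m})$ satisfy $\hgt\le H$. This part of $X$ is covered by $O(H^{11})$ balls of radius $H^{-3}$, and translation by $n(t)$ with $t\in I$ expands distances by $O(H^2)$. Hence for these $y$ the vector $(\Phi(y+t))_{t\in I}$ agrees, up to $O(1/H)$ in each coordinate, with one of $O(H^{11M})$ fixed vectors. By Lemma \ref{lem:moment},
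\[
\frac1{|I|}\sum_{t\in I}\Phi(y+t)\Psi_t(y)\ll H^{-1/4}
\]
outside a set of density $O(1/H)$. Averaging over $y$, we obtain
\[
\E_y\Phi(y)(\Psi(y)-\mu)\ll H^{-1/4}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:mixing}}\label{sec:mixing}
Let $\eta$ be a sufficiently small absolute constant, and put
\[
B=p^\eta,\qquad R=\lfloor B^8\rfloor,\qquad L=R^{20}.
\]
We may assume that $W$ and $\phi$ are real and that $\|W\|,\|\phi\|\le1$. For constant $\phi$, the left-hand side of \eqref{mixing} is a Riemann sum and the error is $O(B^2\sqrt p)$. So we may also assume that $\int_X\phi=0$. Denoting the left-hand side of \eqref{mixing} by $S$, we must show that $S\ll p/B$.

Write $v\gamma=(w_1(v),w_2(v))$, and for $1\le j\le R$ let
\[
\omega_j(v)=w_1(v)+jw_2(v).
\]
The $\Q$-linear map $\omega_j:\Q^2\to F$ is bijective unless the column $\gamma\,(1,j)^{t}$ is proportional to a rational column. A projective transformation that maps three rational points to rational points is rational. So by the assumption on $\gamma$ there are at most two such $j$. Let $\mathcal J$ be the set of the remaining $j$.

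By the prime ideal theorem for the principal class, there is a set $\mathcal K\subset\OO$ of cardinality $\asymp L/\log L$ such that the numbers $\ell_\kappa=|\Nm\kappa|$ are distinct split primes in $[L,2L]$. Multiplying by units, we arrange that every $\kappa\in\mathcal K$ has absolute value $\asymp\sqrt L$ at each infinite place. Define
\[
S_j=\sum_{\kappa\in\mathcal K}\ \sum_{\substack{v\neq0\\ \kappa\mid\omega_j(v)}}W\Bigl(\frac v{\sqrt p}\Bigr)\phi(\Lambda_{[v]\gamma}),\qquad
\mu=|\mathcal J|\sum_{\kappa\in\mathcal K}\frac1{\ell_\kappa}\asymp\frac R{\log L}.
\]

\begin{lem}\label{lem:cover}
We have
\[
S=\frac1\mu\sum_{j\in\mathcal J}S_j+O(p/B).
\]
\end{lem}
\begin{proof}
Since $\Nm(\det\gamma)\ll B^4$, the matrix $\gamma$ is invertible modulo every $\kappa\in\mathcal K$. Thus $v\mapsto v\gamma$ is a bijection from $(\Z/\ell_\kappa\Z)^2$ to $(\OO/\kappa\OO)^2$, and the condition $\kappa\mid\omega_j(v)$ has probability $1/\ell_\kappa$. The conditions attached to different pairs $(j,\kappa)$ are pairwise independent. For different $\kappa$ this is the Chinese remainder theorem. For the same $\kappa$ it holds because the values of $j$ are distinct modulo $\ell_\kappa$.

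Let $m(v)$ be the number of pairs $(j,\kappa)\in\mathcal J\times\mathcal K$ with $\kappa\mid\omega_j(v)$. Any two of the conditions have a common period at most $4L^2$. Summing over the integer points of the square $[-B\sqrt p,B\sqrt p]^2$, we obtain
\[
\sum_v(m(v)-\mu)^2\ll B^2p\mu+R^2L^4B\sqrt p\ll B^2p\mu.
\]
By Cauchy's inequality, inserting the factor $m(v)/\mu$ in $S$ causes an error $O(B^2p\mu^{-1/2})=O(p/B)$.
\end{proof}

\begin{lem}\label{lem:bilinear}
For every $j\in\mathcal J$ we have $S_j\ll p/R^2$.
\end{lem}
\begin{proof}
The linear form $\omega_j$ and its conjugate are linearly independent over $F$. Hence there are $\alpha,\beta\in F$ of height $R^{O(1)}$ such that
\begin{equation}\label{keyidentity}
w_2(v)=\alpha\,\omega_j(v)'+\beta\,\omega_j(v)\qquad(v\in\Q^2).
\end{equation}
Here $\alpha\neq0$, because $\gamma$ is invertible.

In the sum $S_j$ write $\omega_j(v)=\kappa\nu$. Then $\nu$ belongs to the set
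\[
\mathcal N=\{\nu\in\OO:\ 0<|\nu|\ll B^2R\sqrt{p/L}\},\qquad |\mathcal N|\ll R^3p/L.
\]
Every $\nu\in\mathcal N$ has $|\Nm\nu|<p$, so $\nu$ and $\nu'$ are units at $\pp$. We have $v\gamma\bar n(j)=(\omega_j(v),w_2(v))$. Together with \eqref{keyidentity} this gives
\[
\phi(\Lambda_{[v]\gamma})=\Psi_\kappa(\nu'/\nu),\qquad
\Psi_\kappa(y)=\phi\Bigl(z\Bigl(\alpha\frac{\kappa'}{\kappa}y+\beta\Bigr)\bar n(-j)\Bigr).
\]
Therefore
\begin{equation}\label{Sj}
S_j=\sum_{\nu\in\mathcal N}\sum_{\kappa\in\mathcal K}c_\kappa(\nu)\Psi_\kappa(\nu'/\nu),
\end{equation}
where $c_\kappa(\nu)=W(\omega_j^{-1}(\kappa\nu)/\sqrt p)$ if $\kappa\nu\in\omega_j(\Z^2)$, and $c_\kappa(\nu)=0$ otherwise.

We first count the possible vectors $(c_\kappa(\nu))_{\kappa\in\mathcal K}$. The index $q$ of $\omega_j(\Z^2)$ in $\OO$ is $O(B^2R^2)$. The conditions $\kappa\nu\in\omega_j(\Z^2)$ depend only on $\nu\bmod q\OO$, for which there are $q^2\le L$ possibilities. The map $\omega_j^{-1}:F_\infty\to\R^2$ has norm $O(BR)$. Divide the bounded region containing the points $\nu/\sqrt p$ into $O(L^4)$ squares of side $L^{-2}$. On a given square and residue class, each $c_\kappa(\nu)$ varies by $O(1/L)$. So, up to $O(1/L)$ in each coordinate, there are $O(L^5)$ possible vectors.

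If $\kappa_1\ne\kappa_2$ belong to $\mathcal K$, then $\kappa_1'\kappa_2/(\kappa_1\kappa_2')$ is irrational, since its valuations at the conjugate primes $\kappa_1\OO$ and $\kappa_1'\OO$ differ. Hence Theorem \ref{thm:affine}, with $M=1$ and $r\le40$, applies to any product of $40$ functions $\Psi_\kappa$ after equal factors are grouped together. The function $z\mapsto\phi(z\bar n(-j))$ has mean zero and norm $O(R^2)$. If some $\kappa$ occurs exactly once, the average of the product is therefore
\[
\ll R^{80}\max_{r\le40}p^{-\eta(r,1)}\le L^{-20},
\]
provided that $\eta$ is small enough. Lemma \ref{lem:moment} with $k=20$ now gives a set $\mathcal E\subset\Fp$ of density $O(L^5|\mathcal K|^{-10})=O(L^{-4})$ such that the inner sum in \eqref{Sj} is $O(L^{3/4})$ whenever $\nu'/\nu\notin\mathcal E$.

It remains to count the $\nu$ with $\nu'/\nu\in\mathcal E$. Suppose that $\nu_1,\nu_2\in\mathcal N$ and $\nu_1'/\nu_1\equiv\nu_2'/\nu_2\pmod\pp$. Then $(\nu_1'\nu_2-\nu_1\nu_2')/\sqrt D$ is a rational integer that is divisible by $p$ and smaller than $p$ in absolute value. So it vanishes, and $\nu_1/\nu_2\in\Q$. Write $\nu=d\nu_0$, where $d\ge1$ and $\nu_0$ is a primitive vector of the lattice $\OO$. For fixed $d$, each element of $\mathcal E$ comes from at most two $\nu$. The number in question is thus
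\[
\ll\sum_{d\ge1}\min(|\mathcal E|,p/d^2)\ll(p|\mathcal E|)^{1/2}\ll p/L^2.
\]
For these $\nu$ we bound the inner sum trivially. In total,
\[
S_j\ll R^3pL^{-1/4}+p/L\ll p/R^2.\qedhere
\]
\end{proof}

Lemmas \ref{lem:cover} and \ref{lem:bilinear} give $S\ll pR^{-2}\log L+p/B\ll p/B$. This proves Theorem \ref{thm:mixing}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Let $\eta$ be as in Theorem \ref{thm:mixing}. We may assume that $\eta\le\vartheta$. In this section we put
\[
Y=p^{\eta/200},\qquad L=Y^6.
\]
Our goal is the estimate
\begin{equation}\label{goal}
\Sigma(N)\ll p^{1+\epsilon}/Y\qquad(p/Y\le N\le p^{1+\epsilon}).
\end{equation}
By Lemmas \ref{lem:period} and \ref{lem:cusp}, it suffices to prove the same bound for the integrand of \eqref{period} at every $h\in\mathcal F$ with $y(h)\le Y$. Fix such an $h$, so that $|h|\ll Y^{1/2}$. For $z\in X$ define
\[
\phi_0(z)=\sum_{w\in z\ \mathrm{primitive}}W\bigl(w\sqrt{p/N}\bigr),\qquad
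\phi(z)=\phi_0(zh)-\int_X\phi_0,\qquad u_x=\phi(\Lambda_x).
\]
The first sum has $O(p^\epsilon)$ non-zero terms, and each has bounded left-invariant derivatives. Hence $\|\phi_0\|\ll p^\epsilon$, $\|\phi\|\ll Yp^\epsilon$ and $u_x\ll p^\epsilon$. The vectors $v$ with $W(vh/\sqrt N)\neq0$ have length $O(\sqrt{NY})$, which is less than $p$. Such a vector of $\sqrt p\,\Lambda_x$ is primitive in that lattice exactly when it is primitive in $\Z^2$. Thus $P_x(h)=\phi_0(\Lambda_xh)$. By \eqref{new}, the integrand of \eqref{period} equals $\sum_xu_xf(hk_x)$.

Applying \eqref{parametrix} on $\PGL_2(F_\infty)$, we reduce \eqref{goal} to the bound
\begin{equation}\label{Igoal}
\mathcal I:=\sum_xu_x\int_{\PGL_2(F_\infty)}\chi(g)f(hgk_x)\,dg\ll p^{1+\epsilon}/Y,
\end{equation}
where $f$ is admissible and $\chi$ is a fixed real continuous function of compact support. For $\gamma\in K_\pp$ let
\[
C(\gamma)=\sum_{x\in\PP(\Fp)}u_xu_{x\gamma}.
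\]
Trivially, $C(\gamma)\ll p^{1+\epsilon}$.

\begin{lem}\label{lem:corr}
If $\gamma$ satisfies the assumptions of Theorem \ref{thm:mixing}, then
\[
C(\gamma)\ll Y^2p^{1-\eta/3+\epsilon}.
\]
\end{lem}
\begin{proof}
By \eqref{hecke} we have $\sum_xu_x\ll Yp^{1-\vartheta+\epsilon}$. So, with an acceptable error, the factor $u_x$ in $C(\gamma)$ may be replaced by $P_x(h)$. Detecting primitivity by the M\"obius function, we get
\[
\sum_xP_x(h)u_{x\gamma}=\sum_{d\ge1}\mu(d)\sum_{v\ne0}W\Bigl(\frac{dvh}{\sqrt N}\Bigr)\phi(\Lambda_{[v]\gamma}).
\]
The function $\xi\mapsto W(d\sqrt{p/N}\,\xi h)$ has norm $O(dY)$ and is supported in the disc of radius $p^\eta$. As $\int\phi=0$, Theorem \ref{thm:mixing} bounds the inner sum by $O(dY^2p^{1-\eta+\epsilon})$. We use this for $d\le p^{\eta/3}$, and the trivial bound $O(Yp^{1+\epsilon}/d^2)$ for larger $d$.
\end{proof}

\begin{lem}\label{lem:amplifier}
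The estimate \eqref{Igoal} holds.
\end{lem}
\begin{proof}
Above each split prime $\ell\in[L,2L]$ choose exactly one prime ideal $\fl$, with uniformizer $\varpi$, and put $K_\fl=\PGL_2(\OO_\fl)$. Let $\mathcal L$ be the set of the chosen ideals, so that $|\mathcal L|\gg L/\log L$. For $e=1$ and $e=2$, the Hecke operator
\[
\ell^{-e/2}\mathbf 1_{K_\fl a(\varpi^e)K_\fl}
\]
acts on $f$ by the real numbers $\lambda(\fl)$ and $\lambda(\fl)^2-1-1/\ell$, respectively. At least one of them has absolute value $\ge1/2$. Multiply the corresponding function by the sign of its eigenvalue and by the indicator functions of the standard maximal compact subgroups at the finite places other than $\fl$ and $\pp$. Summing over $\fl\in\mathcal L$, we obtain a function $\mathcal A$ on the finite adelic group away from $\pp$. It acts on $f$ by a scalar $\lambda_{\mathcal A}\ge|\mathcal L|/2$. The summands have disjoint supports, so $\int\mathcal A^2\ll|\mathcal L|$.

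Let $\tilde u$ be the function on $\PGL_2(F_\pp)$ that equals $u_x$ on $k_xK_0$ and vanishes outside $K_\pp$. Define
\[
\Xi(g)=\chi(h^{-1}g_\infty)\mathcal A(g_{\rm fin}^{\pp})\tilde u(g_\pp),\qquad
\mathcal P(g)=\sum_{\gamma\in\PGL_2(F)}\Xi(\gamma g).
\]
Unfolding the integrals over $\PGL_2(F)\backslash\PGL_2(\A_F)$, we find that
\[
\int f\mathcal P=\frac{\lambda_{\mathcal A}\,\mathcal I}{p+1},\qquad
\int\mathcal P^2=\sum_{\gamma\in\PGL_2(F)}\int_{\PGL_2(\A_F)}\Xi(\gamma g)\Xi(g)\,dg.
\]
The last integral is a product of three factors. The archimedean factor is $O(1)$, and the finite factor away from $\pp$ is $O(|\mathcal L|)$. The factor at $\pp$ equals $C(\gamma)/(p+1)$ if $\gamma\in K_\pp$ and vanishes otherwise. Let $\mathcal S$ be the set of $\gamma$ for which the product is non-zero. By Cauchy's inequality and \eqref{rankin},
\begin{equation}\label{amplified}
|\mathcal I|^2\ll\frac{p^{1+\epsilon}}{L}\sum_{\gamma\in\mathcal S}|C(\gamma)|.
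\end{equation}

Every $\gamma\in\mathcal S$ lies in the standard maximal compact subgroup at each finite place outside $\mathcal L$. At each infinite place it satisfies
\begin{equation}\label{archsize}
|\gamma|\ll|h|^2|\det\gamma|^{1/2}\ll Y|\det\gamma|^{1/2}.
\end{equation}
Above every rational prime there is a place outside $\mathcal L$. Hence $\mathcal S\cap\PGL_2(\Q)\subset\PGL_2(\Z)$, and by \eqref{archsize} this intersection has $O(Y^4)$ elements. For these we use the trivial bound for $C(\gamma)$.

Represent any other $\gamma\in\mathcal S$ by a matrix whose entries generate an ideal $\mathfrak c$ from a fixed set of integral representatives of the class group. Then $(\det\gamma)=\mathfrak c^2\mathfrak m$, where $\mathfrak m$ divides $\fl_1^2\fl_2^2$ for some $\fl_1,\fl_2\in\mathcal L$. After multiplying $\gamma$ by a unit, we have $\det\gamma\ll L^2$ at each infinite place. By \eqref{archsize}, the entries of $\gamma$ have height $O(YL)$, which is less than $p^\eta$. There are $O((YL)^8)$ such matrices, and Lemma \ref{lem:corr} applies to each of them. Substituting in \eqref{amplified}, we conclude that
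\[
|\mathcal I|^2\ll p^{2+\epsilon}\bigl(Y^4L^{-1}+Y^{10}L^7p^{-\eta/3}\bigr)\ll p^{2+\epsilon}Y^{-2}.\qedhere
\]
\end{proof}

This proves \eqref{goal}. In \eqref{afe} we use \eqref{goal} for $N\ge p/Y$ and \eqref{trivial} for $N<p/Y$. The result is
\[
L(1/2+it,\As\pi)\ll p^{1/2+\epsilon}Y^{-1/2}=p^{1/2-\eta/400+\epsilon},
\]
so Theorem \ref{thm:main} holds with $\delta=\eta/401$.

\end{document}
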